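\documentclass{amsart}
\usepackage{amssymb}
\title{On decomposability of de Rham and Hodge--Tate complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\def\PP{\mathbb P}
\def\QQ{\mathbb Q}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\HT{\overline{\Delta}}
\def\id{\mathrm{id}}
\def\pr{\mathrm{pr}}
\def\dR{\mathrm{dR}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}

\begin{abstract}
A smooth formal scheme over a prism has a Hodge--Tate complex, which for a
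variety in characteristic $p$ is the de Rham complex.
We consider the problem of deciding when this complex is the direct sum of its
cohomology sheaves. In dimension greater than $p$, liftability does not decide it.
We prove that, in every dimension, the complex decomposes if and only if
its spectral sequence with coefficients in the anticanonical bundle degenerates.
In particular, for a proper variety with trivial canonical bundle,
Hodge--de Rham degeneration implies decomposition, and hence
Kodaira--Akizuki--Nakano vanishing.
We also decompose the Hodge--Tate complexes of smooth complete intersections
over an arbitrary bounded prism.
\end{abstract}

\maketitle

\section{Introduction}

Deligne and Illusie \cite{DI} deduced the degeneration and vanishing theorems of
Hodge theory from a decomposition of the de Rham complex in characteristic $p$.
For a smooth variety of dimension at most $p$, they showed that such a
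decomposition exists exactly when the variety lifts modulo $p^{2}$.
They left open what happens in higher dimension.
We treat this problem together with its counterpart in mixed characteristic.

Let $(A,I)$ be a bounded prism in the sense of Bhatt and Scholze \cite{BS},
and let $X$ be a smooth $p$-adic formal scheme of relative dimension $d$ over
$\bar A := A/I$.
Its \emph{Hodge--Tate complex} $\HT_{X}$ is a commutative algebra in the derived
category $D(X)$ of $\cO_{X}$-modules, with cohomology sheaves
\[
\cH^{a}(\HT_{X}) \cong \Omega_{X}^{a}\{-a\}
:= \Omega^{a}_{X/\bar A} \otimes_{\bar A} (I/I^{2})^{\otimes -a}.
\]
If $(A,I)=(W(k),(p))$ for a perfect field $k$, then $X$ is a smooth $k$-scheme
and $\HT_{X}$ is the de Rham complex $F_{*}\Omega^{\bullet}_{X}$.

\begin{defn}
We call $X$ \emph{decomposable} if
$\HT_{X} \cong \bigoplus_{a=0}^{d} \Omega_{X}^{a}\{-a\}[-a]$ in $D(X)$.
\end{defn}

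Which $X$ are decomposable?
For a liftable variety, any $p$ consecutive degrees of the de Rham complex
decompose. This is due to Drinfeld and to Bhatt and Lurie \cite{APC};
see also Achinger and Suh \cite{AS} and Li and Mondal \cite{LM}.
However Petrov \cite{P1} found a liftable variety of dimension $p+1$ which is not
decomposable. He later proved that F-split varieties, and more generally
quasi-F-split ones, are decomposable in every dimension \cite{P2}.
In mixed characteristic, a lifting to $A/I^{2}$ likewise accounts only for the
degrees below $p$; see \cite[Section 4]{BS} and \cite{Min}.

Our answer involves the line bundle $\lambda_{X} := \Omega^{d}_{X}\{-d\}$.
The bottom and top cohomology sheaves of $\HT_{X}$ give morphisms
\[
u : \cO_{X} \to \HT_{X}, \qquad t : \HT_{X} \to \lambda_{X}[-d],
\]
and $t$ induces a map
\[
\tau_{X} : H^{d}(X, \HT_{X} \otimes \lambda_{X}^{-1}) \to H^{0}(X,\cO_{X}).
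\]

\begin{thm}\label{thm-criterion}
The following are equivalent:
\begin{enumerate}
\item $X$ is decomposable.
\item The spectral sequence
\begin{equation}\label{eq-ss}\tag{$*$}
E_{2}^{b,a} = H^{b}(X, \Omega_{X}^{a}\{-a\} \otimes \lambda_{X}^{-1})
\Longrightarrow H^{a+b}(X, \HT_{X} \otimes \lambda_{X}^{-1})
\end{equation}
degenerates at $E_{2}$.
\item The map $\tau_{X}$ is surjective.
\item The morphism $u$ has a left inverse in $D(X)$.
\end{enumerate}
\end{thm}

In characteristic $p$, Condition (3) is a weakening of Mehta and Ramanathan's
criterion for F-splitting \cite{MR}; see Example \ref{ex-F-split}.
The proof uses the Hodge--Tate gerbe of Bhatt and Lurie \cite{BL}.
The idea of combining such a gerbe with a splitting of the structure sheaf is
Petrov's \cite{P2}. For an F-split variety, he trivializes the gerbe by pulling it
back along Frobenius. Our proof that (4) implies (1) adapts his argument, with
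the gerbe pulled back to itself. This is what makes the condition necessary as
well as sufficient, and frees it from the Frobenius of $X$.

For proper varieties, the theorem gives a converse to the passage from
decomposition to degeneration:

\begin{thm}\label{thm-converse}
Let $X$ be a smooth proper variety of dimension $d$ over an algebraically closed
field of characteristic $p$. Give $\omega_{X}^{-p}=F^{*}\omega_{X}^{-1}$ its
canonical connection. Then
\[
\dim H^{d}_{\dR}(X,\omega_{X}^{-p}) \le \sum_{b=0}^{d} h^{b}(X, \wedge^{b} T_{X}),
\]
and equality holds if and only if $X$ is decomposable.
In particular, if $\omega_{X} \cong \cO_{X}$, then $X$ is decomposable if and only if
its Hodge--de Rham spectral sequence degenerates.
\end{thm}

Thus a variety with trivial canonical bundle and degenerate Hodge--de Rham
spectral sequence satisfies Kodaira--Akizuki--Nakano vanishing, whatever $d$ and
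$p$ are (Corollary \ref{cor-vanishing}).
Relations between degeneration and liftability of such varieties are known from
the work of Achinger and Suh \cite{AS} and of Brantner and Taelman \cite{BT}.
Liftability yields decomposition only for $d \le p$, so the new case of the last
assertion is $d>p$.

In mixed characteristic we obtain the next two results. Neither restricts the
dimension or the ramification of the base.

\begin{thm}\label{thm-ci}
Over any bounded prism $(A,I)$, every smooth complete intersection
$X \subset \PP^{n}_{\bar A}$ of relative dimension $d \ge 2$ is decomposable.
\end{thm}

\begin{prop}\label{prop-OC}
Let $C$ be a complete algebraically closed extension of $\QQ_{p}$, and let $(A,I)$
be the perfect prism with $\bar A = \cO_{C}$.
Suppose that $X$ is proper, that $\Omega^{d}_{X} \cong \cO_{X}$, and that
$H^{b}(X,\Omega_{X}^{a})$ is torsion-free whenever $a+b=d+1$.
Then $X$ is decomposable.
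\end{prop}

Our decompositions depend on the choice of a left inverse of $u$.
We do not claim that they are canonical or multiplicative.

\subsection*{Outline of the paper}
Section \ref{sec-prelim} states the results on prismatic cohomology that we use.
Theorem \ref{thm-criterion} is proved in Section \ref{sec-proof}.
Section \ref{sec-converse} contains Theorem \ref{thm-converse} and its consequences.
Section \ref{sec-ci} derives Theorem \ref{thm-ci} from a condition on normal bundles.
Section \ref{sec-stability} concerns the behavior of decomposability under
morphisms and in families, and Section \ref{sec-OC} proves Proposition \ref{prop-OC}.

\subsection*{Conventions}
Smooth formal schemes are quasi-compact, separated and of pure relative dimension.
Varieties are integral and are defined over an algebraically closed field $k$ of
characteristic $p$. For them the prism is $(W(k),(p))$, and $F$ is the absolute
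Frobenius. Stacks are taken for the flat topology on rings in which $p$ is
nilpotent. Direct images to $X$ are taken on its Zariski site.

\section{Preliminaries}\label{sec-prelim}

For a vector bundle $E$, let $\Gamma(E)=\bigoplus_{m}\Gamma^{m}(E)$ be its divided
power algebra. The dual of $\Gamma^{m}(E)$ is $\Sym^{m}(E^{\vee})$.
Put
\[
V := T_{X}\{1\}, \qquad
K := \bigoplus_{a=0}^{d} \wedge^{a} V^{\vee}[-a]
   = \bigoplus_{a=0}^{d} \Omega^{a}_{X}\{-a\}[-a].
\]
Let $G$ be the divided power hull of the zero section of $V$.
It is the flat affine commutative group over $X$ with coordinate ring
$\Gamma(V^{\vee})$ and comultiplication
$x^{[m]} \mapsto \sum_{i} x^{[i]} \otimes x^{[m-i]}$ for $x \in V^{\vee}$.

\begin{thm}[{\cite[Proposition 5.12 and Section 6]{BL}}]\label{thm-gerbe}
There is a gerbe $\pi : X^{\mathrm{HT}} \to X$ banded by $G$ such that
$R\pi_{*}\cO \cong \HT_{X}$ as $\cO_{X}$-algebras.
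It has a section over every affine open subset of $X$.
\end{thm}

For a variety, this gerbe is the de Rham stack, whose direct image of $\cO$ is
$F_{*}\Omega_{X}^{\bullet}$; see \cite[Sections 2.5 and 2.7]{Bh}.

We also need Hodge--Tate complexes of non-smooth algebras.

\begin{thm}[{\cite[Section 7.2]{BS}}]\label{thm-derived}
To a bounded prism $(B,J)$ and a $p$-complete $B/J$-algebra $R$, there is attached
a derived $p$-complete $E_{\infty}$-algebra $\HT_{R/B}$ over $R$, functorially in
the pair $(B,R)$. For smooth $R$, it is $R\Gamma(\Spf R, \HT_{\Spf R})$.
In general it is the derived $p$-completion of the colimit of a functorial sequence
\[
R = \Fil_{0} \to \Fil_{1} \to \Fil_{2} \to \cdots
\]
of complexes of $R$-modules, in which the cone of $\Fil_{m-1}\to\Fil_{m}$ is the
derived $p$-completion of $(\wedge^{m} L_{R/(B/J)})\{-m\}[-m]$.
\end{thm}

The cohomology of the trivial gerbe is well known. We recall the computation,
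because we need it on the level of complexes and over a variable base.

\begin{lem}\label{lem-BG}
Let $q : Z \to X$ be a stack over $X$, and let $\pr : Z \times_{X} BG \to Z$ be the
projection. There is an isomorphism
\[
R(q \circ \pr)_{*}\cO \cong Rq_{*}\cO_{Z} \otimes K,
\]
which is compatible with pull-back along $X$-morphisms $Z' \to Z$.
\end{lem}

\begin{proof}
Consider the divided power de Rham complex
\[
\Gamma(V^{\vee}) \to \Gamma(V^{\vee}) \otimes V^{\vee} \to \cdots \to
\Gamma(V^{\vee}) \otimes \wedge^{d} V^{\vee},
\qquad x^{[m]} \mapsto x^{[m-1]} \otimes x .
\]
By the Poincar\'e lemma, it is a resolution of $\cO$ after any base change.
Its differential commutes with translation by $G$.
It therefore defines a resolution of the structure sheaf of $Z \times_{X} BG$.

The $a$-th term of this resolution is $\sigma_{*} q^{*} \wedge^{a}V^{\vee}$, where
$\sigma : Z \to Z \times_{X} BG$ classifies the trivial torsor.
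The morphism $\sigma$ is affine and $\pr \circ \sigma = \id$.
Hence this term has no higher direct images under $\pr$, and its direct image is
the sheaf $q^{*}\wedge^{a}V^{\vee}$ of forms with constant coefficients.
The differential vanishes on these forms, so $R\pr_{*}\cO \cong q^{*}K$.
Since $K$ is a finite sum of shifted vector bundles, the projection formula gives
the required isomorphism. The resolution is pulled back from $BG$, which
gives the compatibility.
\end{proof}

\section{Proof of Theorem \ref{thm-criterion}}\label{sec-proof}

Clearly (1) implies (2). The map $\tau_{X}$ is the edge map of \eqref{eq-ss} with
target $E_{2}^{0,d}$, so its image is $E_{\infty}^{0,d}$. Hence (2) implies (3).

Assume (3). An element of $\tau_{X}^{-1}(1)$ is a morphism
$v : \lambda_{X}[-d] \to \HT_{X}$ with $t \circ v = \id$.
Using the multiplication of $\HT_{X}$, form the composite
\[
\HT_{X} \otimes \lambda_{X}[-d] \xrightarrow{\id \otimes v}
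\HT_{X} \otimes^{L} \HT_{X} \to \HT_{X} \xrightarrow{t} \lambda_{X}[-d].
\]
Since $u$ is the unit of the algebra, precomposing it with $u \otimes \id$ gives
$t \circ v = \id$. Tensoring with $\lambda_{X}^{-1}[d]$, we obtain a left inverse
of $u$. This is (4).

Finally assume (4), and let $r : \HT_{X} \to \cO_{X}$ satisfy $r \circ u = \id$.
Twisting objects of the gerbe by $G$-torsors defines a morphism
\[
\alpha : X^{\mathrm{HT}} \times_{X} BG \to X^{\mathrm{HT}}
\]
over $X$. By Theorem \ref{thm-gerbe} and Lemma \ref{lem-BG}, we get a morphism
\[
\theta : \HT_{X} \xrightarrow{\alpha^{*}} \HT_{X} \otimes K
\xrightarrow{r \otimes \id} K
\]
in $D(X)$. We show that $\theta$ is an isomorphism.

This can be checked on cohomology sheaves, so we may replace $X$ by an affine open
subset. Then $\pi$ has a section $s$, and $s^{*} : \HT_{X} \to \cO_{X}$ is a second
left inverse of $u$. The difference $r - s^{*}$ factors through the cone of $u$,
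which is a successive extension of the $\wedge^{a}V^{\vee}[-a]$ with $a \ge 1$.
Since $X$ is affine,
\[
\Hom(\wedge^{a}V^{\vee}[-a], \cO_{X}) = H^{a}(X, \wedge^{a}V) = 0 \qquad (a \ge 1).
\]
Therefore $r = s^{*}$. By the compatibility in Lemma \ref{lem-BG},
\[
\theta = (s^{*} \otimes \id) \circ \alpha^{*} = \bigl(\alpha \circ (s \times \id)\bigr)^{*}.
\]
The morphism $\alpha \circ (s \times \id) : BG \to X^{\mathrm{HT}}$ is the
trivialization of the gerbe determined by $s$. It is an equivalence, so $\theta$ is
an isomorphism and (1) holds. \qed

\section{On the converse of the Deligne--Illusie theorem}\label{sec-converse}

Let $X$ be a smooth proper variety and $M$ a line bundle on it.
By the projection formula, $F_{*}\Omega_{X}^{\bullet} \otimes M$ is the direct image
under $F$ of the de Rham complex of $M^{p}=F^{*}M$ with its canonical connection.
Since $k$ is perfect,
\begin{equation}\label{eq-dim}
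\dim H^{n}(X, \HT_{X} \otimes M) = \dim H^{n}_{\dR}(X, M^{p}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-converse}]
We have $\Omega^{d-b}_{X} \otimes \omega_{X}^{-1} \cong \wedge^{b}T_{X}$.
So the right hand side of the inequality is the dimension of the part of the
$E_{2}$ page of \eqref{eq-ss} in total degree $d$.
By \eqref{eq-dim}, the left hand side is the corresponding dimension for
$E_{\infty}$. This proves the inequality, and equality holds if $X$ is decomposable.
Conversely, equality forces $E_{\infty}^{0,d}=E_{2}^{0,d}$.
Then $\tau_{X}$ is surjective, and $X$ is decomposable by Theorem \ref{thm-criterion}.

Now let $\omega_{X} \cong \cO_{X}$. The equality then reads
\[
\dim H^{d}_{\dR}(X) = \sum_{a+b=d} h^{b}(X,\Omega_{X}^{a}),
\]
and it holds if the Hodge--de Rham spectral sequence degenerates.
Conversely, if $X$ is decomposable, then \eqref{eq-dim} with $M=\cO_{X}$ gives the
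analogous equality in every degree, which is degeneration.
\end{proof}

\begin{cor}\label{cor-vanishing}
Let $X$ be a smooth projective variety with $\omega_{X} \cong \cO_{X}$ and
$\dim H^{d}_{\dR}(X) = \sum_{a+b=d} h^{b}(X,\Omega_{X}^{a})$.
Then the Hodge--de Rham spectral sequence degenerates in all degrees, and for every
ample line bundle $L$,
\begin{equation}\label{eq-KAN}
H^{b}(X, \Omega_{X}^{a} \otimes L) = 0 \qquad (a+b>d).
\end{equation}
\end{cor}

\begin{proof}
By Theorem \ref{thm-converse}, $X$ is decomposable and the spectral sequence
degenerates. The vanishing holds on any decomposable smooth projective variety, by
Raynaud's argument in \cite{DI}. Namely \eqref{eq-dim} and the Hodge filtration give
\[
\sum_{a+b=n} h^{b}(\Omega_{X}^{a} \otimes L^{-1})
= \dim H^{n}_{\dR}(X, L^{-p})
\le \sum_{a+b=n} h^{b}(\Omega_{X}^{a} \otimes L^{-p}).
\]
Iterating, we may replace $L^{-p}$ on the right by $L^{-p^{e}}$.
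For $n<d$ and large $e$, the sum is then zero by Serre vanishing and duality.
The Serre dual of the resulting vanishing is \eqref{eq-KAN}.
\end{proof}

The first assertion of the next corollary holds over any bounded prism.

\begin{cor}\label{cor-Fano}
If $H^{a+1}(X,\wedge^{a}T_{X})=0$ for all $a \ge 1$, then $X$ is decomposable.
For a smooth Fano variety, the converse also holds.
\end{cor}

\begin{proof}
The differential of \eqref{eq-ss} leaving $E_{a+1}^{0,d}$ has as its target a
subquotient of $H^{a+1}(X,\wedge^{a}T_{X})\{a\}$.
If these groups vanish, then $\tau_{X}$ is surjective.
For the converse, apply \eqref{eq-KAN} to
$\wedge^{a}T_{X} \cong \Omega^{d-a}_{X} \otimes \omega_{X}^{-1}$.
\end{proof}

So on a smooth Fano variety, \eqref{eq-KAN} for $L=\omega_{X}^{-1}$ and $a+b=d+1$
implies \eqref{eq-KAN} for every ample $L$.

\begin{ex}[F-split varieties]\label{ex-F-split}
For a smooth variety, the last step of the Hodge filtration gives a composite
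\[
H^{0}(X,\omega_{X}^{1-p}) \to H^{d}_{\dR}(X,\omega_{X}^{-p})
\xrightarrow{\tau_{X}} H^{0}(X,\cO_{X}),
\]
which is induced by the Cartier operator.
The variety is F-split exactly when this composite is surjective \cite{MR}.
It is decomposable exactly when the second arrow is surjective.
In particular, we recover the F-split case of Petrov's theorem \cite{P2}.
\end{ex}

\begin{ex}[The twist cannot be omitted]
Achinger and Zdanowicz \cite{AZ} constructed smooth projective varieties which have
degenerate Hodge--de Rham spectral sequence but do not lift to $W_{2}(k)$.
By \cite{DI}, they are not decomposable.
\end{ex}

\section{The complete intersection case}\label{sec-ci}

Let $P$ be a smooth formal scheme over $\bar A$.
By a \emph{$\delta$-lift} of $P$ we mean a smooth $(p,I)$-adic formal $A$-scheme
$\tilde P$ reducing to $P$, together with a $\delta$-structure on its structure sheaf
which extends that of $A$.
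Projective space has a $\delta$-lift, determined on the standard charts by
$\delta(x_{i}/x_{j})=0$.

\begin{prop}\label{prop-normal}
Let $P$ have a $\delta$-lift, and let $X \subset P$ be a smooth closed formal
subscheme with normal bundle $N$. If
\[
H^{1}(X, \Sym^{m} N) = 0 \quad \text{for all } m \ge 1,
\]
then $X$ is decomposable.
\end{prop}

\begin{proof}
Let $\Spf B \subset \tilde P$ be an affine open subset, and let $\Spf R$ be its
intersection with $X$. Then $(B,IB)$ is a bounded prism over $(A,I)$.
Both $B/IB$ and $R$ are smooth over $\bar A$, so the completed cotangent complex of
$R$ over $B/IB$ is $N^{\vee}[1]$. We have
\[
\wedge^{m}(N^{\vee}[1])[-m] \cong \Gamma^{m}(N^{\vee}).
\]
By Theorem \ref{thm-derived}, each term $\Fil_{m}$ attached to $\HT_{R/B}$ is
therefore a finite projective $R$-module placed in degree zero.
Its formation commutes with shrinking $\Spf B$, because this is true of the graded
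pieces. Hence these modules glue to vector bundles $\cD_{m}$ on $X$, with
$\cD_{0}=\cO_{X}$ and exact sequences
\[
0 \to \cD_{m-1} \to \cD_{m} \to \Gamma^{m}(N^{\vee})\{-m\} \to 0 .
\]

Put $r_{0}=\id : \cD_{0} \to \cO_{X}$.
The obstruction to extending a map $r_{m-1} : \cD_{m-1} \to \cO_{X}$ to $\cD_{m}$ lies in
\[
\Ext^{1}(\Gamma^{m}(N^{\vee})\{-m\}, \cO_{X}) = H^{1}(X,\Sym^{m}N)\{m\} = 0 .
\]
So we can choose a compatible sequence of maps $r_{m} : \cD_{m} \to \cO_{X}$.
Since $R$ is derived $p$-complete, they extend uniquely to an $R$-linear map
$\HT_{R/B} \to R$, natural in $\Spf B$.
Functoriality for $A \to B$ now gives natural $R$-linear maps
\[
R \to \HT_{R/A} \to \HT_{R/B} \to R
\]
whose composite is the identity. After sheafification, we obtain a left inverse of
$u : \cO_{X} \to \HT_{X}$, and Theorem \ref{thm-criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ci}]
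Let $X$ be defined by $c=n-d$ forms of degrees $e_{1},\dots,e_{c}$.
Then $N \cong \bigoplus_{j} \cO_{X}(e_{j})$, so $\Sym^{m}N$ is a direct sum of line
bundles $\cO_{X}(l)$.
The Koszul complex of the forms resolves $\cO_{X}(l)$ in $c$ steps by direct sums of
sheaves $\cO_{\PP^{n}}(l')$.
These have no cohomology in degrees $1,\dots,c+1$, because $c+1 \le n-1$.
Hence $H^{1}(X,\cO_{X}(l))=0$ for every $l$, and Proposition \ref{prop-normal} applies.
\end{proof}

\section{Stability of decomposability}\label{sec-stability}

Condition (4) of Theorem \ref{thm-criterion} does not mention differential forms of
positive degree. This lets decomposability descend along morphisms which are only
assumed to split the structure sheaf.

\begin{prop}\label{prop-descent}
Let $f : Y \to X$ be a morphism of smooth formal schemes over $\bar A$ such that
$\cO_{X} \to Rf_{*}\cO_{Y}$ has a left inverse.
If $Y$ is decomposable, then so is $X$.
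\end{prop}

\begin{proof}
Let $r$ be a left inverse of $\cO_{Y} \to \HT_{Y}$. The composite
\[
\HT_{X} \to Rf_{*}\HT_{Y} \xrightarrow{Rf_{*}r} Rf_{*}\cO_{Y} \to \cO_{X}
\]
is a left inverse of $\cO_{X} \to \HT_{X}$.
\end{proof}

\begin{prop}\label{prop-closed}
Let $\cX \to S$ be a smooth proper morphism of varieties with connected fibers.
Suppose that $\sum_{b} h^{b}(\cX_{s}, \wedge^{b}T_{\cX_{s}})$ is independent of
$s \in S(k)$. Then the set of $s \in S(k)$ such that $\cX_{s}$ is decomposable is closed.
\end{prop}

\begin{proof}
Push forward the relative de Rham complex of $\omega_{\cX/S}^{-p}$ along the relative
Frobenius. We get a bounded complex of vector bundles with linear differentials,
whose formation commutes with base change on $S$.
So $\dim H^{d}_{\dR}(\cX_{s},\omega_{\cX_{s}}^{-p})$ is upper semicontinuous in $s$.
By Theorem \ref{thm-converse}, it is bounded by the given constant, and the set in
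question is the locus where the bound is attained.
\end{proof}

\begin{prop}\label{prop-Fano-lift}
Let $X$ be smooth and proper over $\bar A$. Suppose that its geometric fibers over
the closed points of $\Spec \bar A$ are decomposable Fano varieties.
Then $X$ is decomposable.
\end{prop}

\begin{proof}
By \eqref{eq-KAN}, on each of these fibers $H^{b}(\wedge^{a}T)=0$ for $b>a$.
The complex $R\Gamma(X,\wedge^{a}T_{X})$ is the limit of a compatible system of perfect
complexes over the rings $\bar A/p^{n}$.
It is therefore perfect over $\bar A$, and its derived base changes compute the
cohomology of the fibers \cite[Tag 09AW]{Stacks}.
By Nakayama's lemma, $H^{b}(X,\wedge^{a}T_{X})=0$ for $b>a$.
Now apply Corollary \ref{cor-Fano}.
\end{proof}

\begin{ex}
\begin{enumerate}
\item Let $f : Y \to X$ be a proper morphism of smooth varieties, and let $\chi$ be
the Euler characteristic of the structure sheaf of the generic fiber.
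The algebra $Rf_{*}\cO_{Y}$ is a perfect complex, and the trace of multiplication is a
morphism $Rf_{*}\cO_{Y} \to \cO_{X}$ sending $1$ to $\chi$.
So Proposition \ref{prop-descent} applies whenever $p \nmid \chi$, however singular
the other fibers are.
\item Flag varieties are Fano and F-split \cite{MR}.
By Example \ref{ex-F-split} and Proposition \ref{prop-Fano-lift}, the flag schemes of
reductive groups are decomposable over every bounded prism.
\end{enumerate}
\end{ex}

\section{Proof of Proposition \ref{prop-OC}}\label{sec-OC}

Here $I$ is principal, so $\lambda_{X} \cong \cO_{X}$, and \eqref{eq-ss} is the spectral
sequence
\[
E_{2}^{b,a} = H^{b}(X,\Omega_{X}^{a})\{-a\} \Longrightarrow H^{a+b}(X,\HT_{X}).
\]
After inverting $p$, it becomes the Hodge--Tate spectral sequence of the rigid generic
fiber of $X$; see \cite[Theorem 17.2]{BS} and \cite[Section 8]{BMS}.
That spectral sequence degenerates for every smooth proper rigid space over $C$
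\cite[Theorem 13.3]{BMS}. Hence every differential of \eqref{eq-ss} has torsion image.

We claim that for each $j \ge 2$, the terms of $E_{j}$ of total degree $d+1$ are
torsion-free. For $j=2$, this is the hypothesis.
If it holds for $j$, then the differentials of $E_{j}$ arriving in total degree $d+1$
vanish. The terms of $E_{j+1}$ of that degree are then submodules of those of $E_{j}$,
which proves the claim.

It follows that all differentials leaving total degree $d$ vanish.
In particular $E_{\infty}^{0,d}=E_{2}^{0,d}$, so $\tau_{X}$ is surjective.
By Theorem \ref{thm-criterion}, $X$ is decomposable. \qed

\end{document}
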